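# Saturated ferromagnetism for continuum electrons with screened Coulomb repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider spin-½ electrons in two or three continuous dimensions with screened Coulomb repulsion, of any strength and any screening length. We construct a smooth periodic potential for which, at a fixed positive density and in arbitrarily large volumes, every ground state has maximal total spin. The Hamiltonian is the full spin-independent Schrödinger operator, with no band projection, ultraviolet cutoff or mean-field approximation. The result persists under small bounded changes of the potential.

## 1. Introduction

Heisenberg proposed that ferromagnetism arises from the Pauli principle and spin-independent repulsion. Verifying this in a realistic quantum system is one of Simon's 1984 problems [1]. For the Schrödinger equation in one dimension, Lieb and Mattis [2] proved that ferromagnetism never occurs.

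The best positive results concern lattice models.

- Thouless [3] and Nagaoka [4] treated one hole and infinite repulsion.
- Lieb [5] proved ferrimagnetism, and Mielke [6] and Tasaki [7] proved flat-band ferromagnetism.
- Tasaki [8] proved saturated ferromagnetism for special non-flat bands. For general small perturbations of the hopping he proved stability against one spin flip [9].
- Katsura and Miyao [10] recently proved stability of a one-hole ferromagnet under phonon and photon couplings.

The global results rely on exact sign or algebraic structure, which the corrections to a tight-binding model destroy. Tasaki calls the passage to continuum systems "a formidably difficult but a challenging problem" [8, §3.3]. I know of no earlier proof of ferromagnetic ground states at positive density for a continuum Schrödinger operator with a finite periodic potential and a repulsive pair potential.

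### The result

Let $d\in\{2,3\}$. Let $w:(0,\infty)\to[0,\infty)$ be nonincreasing and not identically zero, with
$$w(r)\le Ce^{-\kappa r}/r\qquad\text{for some }C,\kappa>0 .$$
Choose a radial $v\in C_c^\infty(\mathbb R^d)$, $v\le0$, such that the lowest eigenvalue $-\delta^2$ of $-\Delta+v$ satisfies $0<2\delta\le\kappa$. A suitable multiple of any nonzero well has this property. Let $\varphi>0$ be the normalized ground state.

Put $B=(2\mathbb Z)^2$ if $d=2$, and $B=\{x\in\mathbb Z^3:x_1\equiv x_2\equiv x_3 \bmod 2\}$ if $d=3$. Put $A=\mathbb Z^d\setminus B$. Every unit square has exactly one vertex in $B$. For a lattice spacing $R$ define
$$t=\int|v(y)|\varphi(y)\varphi\big(y-(R,0,\dots)\big)dy,\qquad b=Rt,\qquad \theta=\frac{2b}{\int|v|\varphi^2},$$
$$V_R(y)=\sum_{x\in\mathbb Z^d}\big(1-\theta 1_B(x)\big)v(y-Rx).$$
For even $L\ge6$ let $\mathbb T=(\mathbb R/LR\mathbb Z)^d$, with the torus distance. On $\bigwedge^N L^2(\mathbb T;\mathbb C^2)$ consider
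$$H_N=\sum_{i=1}^N\big(-\Delta_i+V_R(y_i)+V'(y_i)\big)+\sum_{i<j}w(|y_i-y_j|).$$
Here $V'$ is any real function with $\|V'\|_\infty\le e^{-2\delta R}$. Let $E(N)$ be the ground state energy, and $E(N,S)$ the lowest energy at total spin $S$.

**Theorem 1.** *For every sufficiently large $R$ there are $\gamma>0$ and $\mu\in\mathbb R$ such that the following holds for all even $L\ge6$ and all such $V'$, with $N_0=\frac34L^d$.*

1. *The ground states of $H_{N_0}$ form a single multiplet of spin $N_0/2$.*
2. *$E(N_0,S)\ge E(N_0)+\gamma L^{-2}(N_0/2-S)$ for every $S$.*
3. *$E(N)\ge E(N_0)+\mu(N-N_0)+\gamma|N-N_0|$ for every $N$.*

Thus the system is a ferromagnetic insulator, and an open interval of chemical potentials selects its density. The theorem does not cover unscreened Coulomb forces, point nuclei or positive temperature.

### The method

We start from Sacchetti's derivation of the tight-binding approximation for the nonlinear Schrödinger equation [11]. He expands in orthonormal orbitals localized in the wells, scales a perturbing potential with the exponentially small hopping, and controls the coupling to higher bands by inverting the Hamiltonian across the gap. Here the perturbing potential raises the $B$-wells. The resulting lattice model is dominated by three-electron ring exchange, which Thouless [3] observed to be ferromagnetic. See [12] for related perturbative calculations.

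The difficulty is that the tight-binding error is proportional to $L^d$, while the spin gap is of order $L^{-2}$. We therefore repeat the elimination infinitely often, until every error term annihilates locally aligned states. Spin symmetry lets us solve each elimination problem in the fully polarized sector, which has a gap. This gives Theorem 2, a new stability theorem for gapless ferromagnets with unbounded interactions. Its iteration is modelled on that of Bravyi, Hastings and Michalakis [13] for gapped systems, and its relative form bounds follow Yarotsky [14].

## 2. A stability theorem for ferromagnets

### Setting

Regard $A,B$ as subsets of $\Lambda=(\mathbb Z/L\mathbb Z)^d$. A *box* is a set $X(x,r)=\{z:|z-x|_\infty\le r\}$ with $r\ge1$. In every box $X$, the set $A\cap X$ is connected by nearest-neighbour bonds. Indeed, this holds in each unit square or cube, and adjacent ones share an $A$-site.

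Each site carries a Hilbert space $\mathfrak h_x$ with a unit vector $u_x$. Let $\mathcal F_X$ be the fermionic Fock space over $\bigoplus_{x\in X}\mathfrak h_x\otimes\mathbb C^2$. An operator or form is *invariant* if it commutes with particle number and spin rotations. It is *supported in $X$* if it is invariant and acts only on the first factor of $\mathcal F_\Lambda=\mathcal F_X\otimes\mathcal F_{X^c}$.

We use the following notation.

- $p_x$ projects $\mathcal F_{\{x\}}$ onto $u_x\otimes\mathbb C^2$ if $x\in A$, and onto the vacuum if $x\in B$. Also $P_X=\prod_{x\in X}p_x$.
- $\Pi_X\le P_X$ projects onto the states in which the spins on $A\cap X$ have maximal total spin. Its range in $\mathcal F_X$ is irreducible. Its all-up vector is $\Omega_X$, and $\Omega=\Omega_\Lambda$.
- For distinct $x,z\in A$, $D_{xz}$ is $p_xp_z$ times the singlet projection. The sum over nearest-neighbour pairs in $A\cap X$ is $D_X$, and $D=D_\Lambda$.
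- $k_x$ is a self-adjoint operator supported at $x$, possibly unbounded, with $k_xp_x=0$ and $k_x\ge1-p_x$. Put $K_X=\sum_{x\in X}k_x$ and $K=K_\Lambda$.

Let $\mathcal Q$ be the form domain of $K$, with norm $\|(1+K)^{1/2}\Psi\|$. Forms are Hermitian and are also viewed as maps $\mathcal Q\to\mathcal Q^*$. Let $\|G\|_*$ be the least $c$ with $\pm G\le c(1+K)$. If $G$ is supported in $X$, one may replace $K$ by $K_X$ here, by testing on vectors $\Psi\otimes\Omega_{X^c}$.

A form $G$ is *reduced on $X$* if it is supported in $X$ and $G\Pi_X=0$. It is then reduced on every larger set.

**Theorem 2.** *There are $q_0,M_0$, depending only on $d$, with the following property. Let $M\ge M_0$. Suppose that $F=\sum_xF_x$, where $F_x$ is reduced on $X(x,M)$, and*
$$\|F_x\|_*\le M,\qquad F\ge (K+D)/M .$$
*Suppose that $G=\sum_x\sum_{r\in\mathbb N}G_{x,r}$, where $G_{x,r}$ is supported in $X(x,r)$ and $\|G_{x,r}\|_*\le M^{-q_0}e^{-r}$. Then there are $E\in\mathbb R$ and an invariant unitary $U$, with $U\mathcal Q=\mathcal Q$, such that*
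$$U^*(F+G)U-E\ge\frac{K+D}{2M},$$
*and the left side annihilates $\operatorname{Ran}\Pi_\Lambda$.*

### Two elementary lemmas

**Lemma 3.** *For every box $X$,*
$$1-\Pi_X\le(1-P_X)+2|X|^3D_X. \tag{1}$$
*If $G$ is reduced on $X$, then $\pm G\le2|X|^3\|G\|_*(K_X+D_X)$.*

*Proof.* For $n$ spins of total spin $S$, the sum of all pair singlet projections equals
$$\tfrac12(n/2-S)(n/2+S+1). \tag{2}$$
This is at least $1$ unless $S=n/2$. The exchange of the endpoints of a path of length $l$ is a product of exchanges along its bonds, each used at most twice. By the triangle and Cauchy–Schwarz inequalities,
$$D_{xz}\le4l\sum_{e\in\text{path}}D_e\qquad\text{on }\operatorname{Ran}P_{\text{path}}. \tag{3}$$
Summing over pairs proves (1). For reduced $G$, use $\pm G\le\|G\|_*(K_X+1-\Pi_X)$. ∎

A *layer* is a product of unitaries, called *gates*, with disjoint supports. A *circuit* is a product of layers. The *light cone* of $X$ is obtained by adding, layer by layer, the supports of the gates that meet the current set.

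**Lemma 4.** *Let $U$ have $n$ layers, and suppose each gate $g$, with support $Z$, satisfies $g^*(1+K_Z)g\le a(1+K_Z)$. If $G$ is supported in $X$, then $U^*GU$ is supported in the light cone $X'$, and $\|U^*GU\|_*\le a^n|X'|\,\|G\|_*$.*

*Proof.* Gates that miss the current support cancel. If $X_1$ is the support after one layer, conjugation by the remaining gates sends $|X_1|+K_{X_1}$ to at most $a(|X_1|+K_{X_1})$. Iterate. ∎

### One elimination step

**Lemma 5.** *There is $C_1=C_1(d)$ such that the following holds for $q\ge C_1$ and $M$ large in terms of $q,d$. Let $\ell\ge M^{128}$ and $\eta=\ell^{-q}$. Let $F_x$ be reduced on $X(x,\ell)$, with $\|F_x\|_*\le2M$, and assume that $F=\sum F_x$ satisfies*
$$(K+D)/(2M)\le F\le M^{15}(K+D). \tag{4}$$
*Let $G_x$ be supported in $X(x,\ell)$, with $\|G_x\|_*\le\eta$. Then there is a circuit $U$ such that*
$$U^*\Big(F+\sum G_x\Big)U=\mathrm{const}+F+\sum F'_x+\sum G'_x .$$
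*Here $F'_x$ is reduced on $X(x,\ell^{3/2})$, $G'_x$ is supported there, and*
$$\|F'_x\|_*\le\ell^{C_1}\eta,\qquad \|G'_x\|_*\le\ell^{C_1}\eta^2 .$$
*The circuit has at most $C_1$ layers. Its gates have diameter at most $\ell^{4/3}$ and satisfy $\|g^{\pm1}-1\|_{\mathcal Q\to\mathcal Q}\le\ell^{C_1}\eta$.*

*Proof.* Constants $C$ in this proof depend only on $d$.

*Inversion in the polarized sector.* Subtracting constants, assume $\langle\Omega,G_x\Omega\rangle=0$ and $\|G_x\|_*\le2\eta$. Let $\mathcal P$ consist of the all-up vectors in $\mathcal Q$ that have $|A|$ electrons and are orthogonal to $\Omega$. On $\mathcal P$ we have $K\ge1$ and $D=0$. Invariance and $F\Omega=0$ show that $K^{-1}F$ preserves $\mathcal P$, and that $K^{-1}G_x\Omega\in\mathcal P$.

The operator $I=1-M^{-15}K^{-1}F$ is self-adjoint on $\mathcal P$ for the inner product $\langle\cdot,K\cdot\rangle$. By (4), $0\le I\le1-\frac12M^{-16}$. Put
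$$n=\lfloor\ell^{1/4}\rfloor,\qquad \xi_x=M^{-15}\sum_{i=0}^{n-1}I^iK^{-1}G_x\Omega .$$
Then $K^{-1}(G_x\Omega-F\xi_x)=I^nK^{-1}G_x\Omega$. Since $\|I^n\|\le e^{-\ell^{1/8}/3}\le\eta$, we get
$$\|\xi_x\|_{\mathcal Q}\le\ell\eta,\qquad \|G_x\Omega-F\xi_x\|_{\mathcal Q^*}\le C\eta^2. \tag{5}$$

*Locality.* Call a vector localized in $X$ if it has the form $\Psi'\otimes\Omega_{X^c}$. The operator $K^{-1}$ preserves this property. A term $F_z$ annihilates such a vector unless $X(z,\ell)$ meets $X$. Hence $\xi_x=\xi'_x\otimes\Omega_{X^c}$, where $X=X(x,\rho)$ and $\rho=2n\lceil\ell\rceil$.

The vector $\xi'_x$ has $|A\cap X|$ electrons, all up. It is therefore a highest-weight vector of the same spin as $\Omega_X$. So there is an operator $\sigma_x=\sigma_x\Pi_X$, supported in $X$, with $\sigma_x\Omega_X=\xi'_x$. The anti-Hermitian operator $\mathcal S_x=\sigma_x^*-\sigma_x$ satisfies
$$\mathcal S_x\Omega=-\xi_x,\qquad\|\mathcal S_x\|_{\mathcal Q\to\mathcal Q}\le2\ell\eta .$$
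The norm bound follows from Schur's lemma.

*The circuit.* Partition $\Lambda$ into rectangular blocks with sides between $\min(\rho,L)$ and $2\rho$. To a block $Z$ assign the gate $\exp\sum_{x\in Z}\mathcal S_x$. Each gate overlaps at most $C$ others, so the gates can be arranged in at most $C+1$ layers. This defines $U$.

The light cone of $X(z,\ell)$ involves at most $C$ gates and lies in $X(z,\ell^{3/2})$. Expanding these gates in the operator norm of $\mathcal Q$ gives
$$U^*(F_z+G_z)U=F_z+G_z+\sum_x[F_z,\mathcal S_x]+O(\ell^C\eta^2),$$
with remainder supported in that box. Regroup the first-order terms as
$$\widehat G_x=G_x+\sum_z[F_z,\mathcal S_x].$$
This form is supported in $X'=X(x,\ell^{3/2})$ and has norm at most $\ell^C\eta$. Moreover $\widehat G_x\Omega=G_x\Omega-F\xi_x$. By (5) and Schur's lemma, $\|\widehat G_x\Pi_{X'}\|_{\mathcal Q\to\mathcal Q^*}\le C\eta^2$.

Take $F'_x=(1-\Pi_{X'})\widehat G_x(1-\Pi_{X'})$, and put the remaining terms into $G'_x$. ∎

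### Proof of Theorem 2

Set
$$q=2C_1+40,\quad q_0=128q,\quad \ell_0=M^{128},\quad \ell_{j+1}=\ell_j^{3/2},\quad \eta_j=\ell_j^{-q}.$$
Lemma 3 gives $F\le M^{14}(K+D)$ for large $M$. We apply Lemma 5 successively at the scales $\ell_j$, producing circuits $U_j$. Initially the perturbation consists of the terms $G_{x,r}$ with $r\le\ell_0/2$.

After step $j$, add the reduced terms $F'_x$ to $F_x$. They satisfy $\|F'_x\|_*\le\ell_j^{-1}$, and Lemma 3 gives
$$\pm\sum_xF'_x\le C\ell_j^{6d+C_1}\eta_j(K+D)\le\ell_j^{-1}(K+D).$$
Since $\sum_j\ell_j^{-1}\le1/(2M)$, the hypotheses of Lemma 5 on $F$ persist.

The next perturbation has two parts. The terms $G'_x$ have norm at most $\eta_{j+1}/2$. The second part consists of the $G_{x,r}$ with $\ell_j/2<r\le\ell_{j+1}/2$, conjugated by $U_0\cdots U_j$. Their light cones lie in $X(x,\ell_{j+1})$. By Lemma 4, their total norm at $x$ is at most
$$4^{C_1(j+1)}(3\ell_{j+1})^d\sum_{r>\ell_j/2}e^{-r}\le\eta_{j+1}/2 .$$
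This closes the induction. All conditions on $M$ are independent of $L$.

Now fix $L$. We have $\|U_j^{\pm1}-1\|_{\mathcal Q\to\mathcal Q}\le e^{|\Lambda|/\ell_j}-1$, which is summable. Thus $U_0\cdots U_j$ and its inverse converge on $\mathcal Q$, and the limit $U$ is an invariant unitary. The current perturbation and the terms not yet included tend to zero in $\|\cdot\|_*$. The reduced parts converge to a form that satisfies (4) and annihilates $\operatorname{Ran}\Pi_\Lambda$. The additive constants therefore converge too. ∎

## 3. The many-body tight-binding reduction

Put $\tau=e^{-\delta R}$. We write $f\lesssim g$, or $f=\widetilde O(g)$, for a bound by $R^Cg$ at large $R$, with $C$ depending only on $d,v,w$. We write $z\sim x$ when $|z-x|_\infty$ is at most a constant depending only on $d$. This constant may change between occurrences. All estimates are uniform in $L$, $N$ and $V'$.

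Outside a ball, $\varphi$ is a multiple of the Green function of $-\Delta+\delta^2$. Hence $\varphi+|\nabla\varphi|\le Ce^{-\delta|y|}$ and $\tau\lesssim b\lesssim\tau$.

Given spaces $\mathfrak h_x\ni u_x$, let $n_x$ be the particle number at $x$, and let $c_{x\sigma}$ annihilate $u_x$ with spin $\sigma$. Let $\Theta_x$ project onto the states in which $x$ is empty or holds exactly one electron, in the orbital $u_x$. Put $\Theta_X=\prod_{x\in X}\Theta_x$ and
$$K^0=\sum_x(1-p_x),\qquad \mathcal T=-\sum_{|x-z|=1}\Theta_x\Theta_z\sum_\sigma c^*_{z\sigma}c_{x\sigma}\,\Theta_x\Theta_z ,$$
where the last sum is over ordered pairs. Let $H=\bigoplus_NH_N$, let $\mathcal N$ be the number operator, and set $\mu=b-\delta^2$.

**Proposition 6.** *There are a decomposition $L^2(\mathbb T)=\bigoplus_x\mathfrak h_x$, unit vectors $u_x\in\mathfrak h_x$, and self-adjoint operators $Y_x$ supported at $x$, with*
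$$Y_x\Theta_x=0,\qquad Y_x\ge1-\Theta_x,\qquad Y_x\ge n_x(n_x-1),$$
*such that the following holds. Put $Y_X=\sum_{x\in X}Y_x$, $Y=Y_\Lambda$ and $k_x=1-p_x+Y_x/b$. Then $H$ and $K$ have the same form domain at each particle number, and*
$$b^{-1}(H-\mu\mathcal N)=\mathrm{const}+K^0+R^{-1}\mathcal T+\sum_xF_x^{\rm hi}+\sum_{x,r}G_{x,r}. \tag{6}$$
*Each $F^{\rm hi}_x$ is supported in a box $X$ of bounded radius about $x$, each $G_{x,r}$ is supported in $X(x,r)$, and*
$$\pm F_x^{\rm hi}\lesssim Y_X/b,\qquad Y/b\lesssim\sum_xF_x^{\rm hi},\qquad\|G_{x,r}\|_*\lesssim\tau^{0.3}e^{-2r}.$$

The proof has five steps.

### Step 1. The site spaces

Let $\mathcal C_x=Rx+[-R/2,R/2)^d$. Sharp restriction to cubes does not decompose $H^1(\mathbb T)$ into a direct sum, so we use Coifman–Meyer folding [15].

Let $\vartheta$ be smooth on $[0,1]$, equal to $\pi/4$ at $0$ and to zero near $1$. At a one-dimensional cut, placed at $0$, set
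$$\binom{(\Phi f)(s)}{(\Phi f)(-s)}=\begin{pmatrix}\cos\vartheta(s)&\sin\vartheta(s)\\-\sin\vartheta(s)&\cos\vartheta(s)\end{pmatrix}\binom{f(s)}{f(-s)},\qquad0<s<1.$$
A piecewise $H^1$ function is continuous at the cut exactly when $(\Phi f)(0-)=0$. Apply this at every cut in every coordinate. The resulting unitary $\Phi$ maps $H^1(\mathbb T)$ onto $\bigoplus_x\mathcal D_x$, where $\mathcal D_x\subset H^1(\mathcal C_x)$ consists of the functions vanishing on the $d$ upper faces.

Let $\psi_x$ be $\varphi(\cdot-Rx)$, cut off smoothly between radii $2R$ and $2R+1$. Let $e_x$ be $\varphi(\cdot-Rx)$, cut off between radii $0.4R-1$ and $0.4R$ and normalized. The $e_x$ are orthonormal and fixed by $\Phi$. With $f_x=\psi_x-e_x$, the decay of $\varphi$ gives
$$\|f_x\|_{H^1}\lesssim\tau^{0.4},\qquad|\langle f_z,e_x\rangle|\lesssim\tau^{0.8}\quad\text{for all }x,z .$$
Put $s_z=|f_z\rangle\langle e_z|-|e_z\rangle\langle f_z|$. Let $\mathcal O$ be the product of the $e^{s_z}$, arranged in boundedly many layers with disjoint supports. Define
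$$J=\mathcal O\Phi^{-1},\qquad\mathfrak h_x=JL^2(\mathcal C_x),\qquad u_x=Je_x .$$
Expanding the boundedly many factors that act on $e_x$ gives
$$\|u_x-\psi_x\|_{H^1}\lesssim\tau^{0.8}. \tag{7}$$
The maps $J^{\pm1}$ connect only cubes with $z\sim x$, and they are uniformly bounded on piecewise $H^1$. Also $H^1(\mathbb T)=\bigoplus_xJ\mathcal D_x$.

### Step 2. One-particle estimates

Let $h=-\Delta+V_R+V'+\delta^2$ and $v_x=v(\cdot-Rx)$. In $L^2$,
$$h\psi_z=\sum_{x\ne z}v_x\psi_z+\theta\sum_{x\in B}|v_x|\psi_z+\widetilde O(\tau^2).$$
In particular $\|h\psi_z\|\lesssim\tau$. Distinct sites that are not neighbours are at distance at least $\sqrt2$. Together with (7), this gives
$$\|hu_x\|_{H^{-1}}\lesssim\tau^{0.8},\qquad\langle u_x,hu_z\rangle=2b\,1_{x=z\in B}-t\,1_{|x-z|=1}+\widetilde O(\tau^{1.4}). \tag{8}$$
The matrix element vanishes unless $z\sim x$.

Let $Q_x$ project onto $\mathfrak h_x\ominus\mathbb Cu_x$, and put $Q=\sum Q_x$. We claim that
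$$\langle f,(h-b)f\rangle\ge c\|f\|_{H^1}^2\qquad\text{if }f=Qf. \tag{9}$$
Take a partition $\chi_\infty^2+\sum\chi_x^2=1$ with gradients $O(1/R)$. Choose $\chi_x=1$ within distance $0.4R$ of $Rx$, and $\chi_x=0$ beyond $0.45R$. Use the IMS localization formula, the bound $h\ge\delta^2-o(1)$ on the support of $\chi_\infty$, and
$$-\Delta+v+\delta^2\ge c(1-|\varphi\rangle\langle\varphi|).$$
Since $f\perp u_x$, (7) gives $\sum_x|\langle\chi_xf,\varphi(\cdot-Rx)\rangle|^2\lesssim\tau^{0.8}\|f\|^2$. This proves (9) with the $L^2$ norm. The $H^1$ version follows because the potential is uniformly bounded.

### Step 3. Comparison of local energies

Write the interaction as $\sum W_{xz}$ over unordered pairs, including $x=z$. Here $W_{xz}\ge0$ is the interaction between electrons in $\mathcal C_x$ and electrons in $\mathcal C_z$. Define
$$\mathcal E_x=d\Gamma\big(\|\cdot\|^2_{H^1(\mathcal C_x)}\big)+W_{xx}$$
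on piecewise $H^1$ vectors, where $d\Gamma$ denotes second quantization.

Choose $w_0>0$ and $r_w\in(0,1]$ with $w\ge w_0$ on $(0,r_w]$. Divide $\mathcal C_x$ into $O(R^d)$ cells of diameter at most $r_w$. By Cauchy–Schwarz, the number $\nu_x$ of electrons in $\mathcal C_x$ satisfies
$$\nu_x^2\lesssim W_{xx}+\nu_x\le\mathcal E_x. \tag{10}$$

**Lemma 7.** *Let $Z$ be a union of at most $3^d$ cubes, and let $\pi:Z\to\mathbb R^d$ be an isometry on each cube. Then*
$$\sum_{i<j}1_{y_i,y_j\in Z}\,w(|\pi y_i-\pi y_j|)\lesssim\sum_{\mathcal C_z\subset Z}\mathcal E_z .$$

*Proof.* Fix the cube containing each electron, and let $n$ electrons lie in $Z$. Let $\rho_i$ be the distance from $\pi y_i$ to the nearest other image.

For $r>0$, tile $\mathbb R^d$ by cubic cells of diameter $r/2$. Let $n_{\alpha z}$ count the electrons of $\mathcal C_z$ with $\rho_i<r$ whose images lie in cell $\alpha$. The number of image pairs at distance less than $r$ is at most
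$$C\sum_{\alpha,z}n_{\alpha z}^2=C\sum_{\alpha,z}n_{\alpha z}(n_{\alpha z}-1)+C\,\#\{i:\rho_i<r\}.$$
The first sum on the right counts only pairs in a common cube at distance less than $r$. Since $w$ is nonincreasing, integration over its level sets bounds the interaction in the lemma by $C\sum_zW_{zz}+C\sum_i\rho_i^{-1}$.

With the other electrons fixed, $\rho_i^{-1}$ has weak $L^d$ norm at most $Cn^{1/d}$ as a function of $y_i$. Apply the standard Sobolev–Lorentz embedding $W^{1,1}\subset L^{d/(d-1),1}$ on a cube to $|f|^2$. This gives
$$\int_{\mathcal C_z}\rho_i^{-1}|f|^2\lesssim n^{1/d}\|f\|_2\|f\|_{H^1}\le\|f\|_{H^1}^2+n\|f\|_2^2 .$$
Sum over $i$ and use (10). ∎

Let a prime denote transport to the site spaces, so that $\mathcal E'_x=\Gamma(J)\mathcal E_x\Gamma(J)^*$. We claim that
$$\mathcal E'_x\lesssim1+\sum_{z\sim x}\mathcal E_z,\qquad\mathcal E_x\lesssim1+\sum_{z\sim x}\mathcal E'_z. \tag{11}$$
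For the kinetic parts alone this follows from Step 1. We treat the two factors of $J$ separately.

For $\Phi$, enlarge $\mathcal C_x$ by $1$ on every side, and let $\pi$ fold the enlarged cube onto $\mathcal C_x$ by reflections. The pair interaction $w(|\pi y-\pi y'|)$ on the enlarged cube dominates $W_{xx}$ and commutes with $\Gamma(\Phi)$. Lemma 7 therefore bounds the conjugates of $W_{xx}$ by $\Gamma(\Phi)^{\pm1}$.

For $\mathcal O$, write, with spin sums suppressed,
$$\mathcal E_x(\Psi)=\int_{\mathcal C_x}\big(\|a(y)\Psi\|^2+\|\nabla a(y)\Psi\|^2\big)+\frac12\iint_{\mathcal C_x^2}w\,\|a(y)a(y')\Psi\|^2 .$$
The Sobolev inequality gives
$$\sup_{y'}\int w(|y-y'|)|g(y)|^2dy\le C\|g\|^2_{H^1}. \tag{12}$$
By (12) and the anticommutation relations, $a(g)$ and $a^*(g)$ have operator norm at most $C\|g\|_{H^1}$ for the norm $(\|\Psi\|^2+\mathcal E_x(\Psi))^{1/2}$. Hence each $\exp(\pm d\Gamma(s_z))$ is uniformly bounded for this norm. Only boundedly many factors affect $\mathcal E_x$, so (11) follows.

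Now define, with one-particle form domain $J\mathcal D_x$,
$$T_x=d\Gamma\big(\|J^{-1}Q_x\,\cdot\,\|^2_{H^1(\mathcal C_x)}\big),\qquad Y_x=T_x+W'_{xx}+n_x(n_x-1).$$
This is a closed nonnegative form with the three properties listed in the proposition. At fixed particle number the form domain of $K$ is $H^1$. The orbital $u_x$ holds at most two electrons, so (10) gives
$$1+Y_x\lesssim1+\mathcal E'_x\lesssim1+Y_x. \tag{13}$$
Likewise, the kinetic part of $\mathcal E_x$ is $\lesssim1+\sum_{z\sim x}T_z$.

### Step 4. The decomposition

The choice of $k_x$ gives
$$\|(1-\Theta_X)\Psi\|^2\le Y_X(\Psi)\le b\|\Psi\|^2_{\mathcal Q}. \tag{14}$$

*Nearby interactions.* If $|x-z|_\infty\le1$, then $W_{xz}$ is supported in a box $X$ of bounded radius, which we choose so that
$$W_{xz}\lesssim1+Y_X,\qquad\Theta_XW_{xz}\Theta_X\lesssim\tau^{1.6}. \tag{15}$$
The first bound follows from Lemma 7, (11) and (13).

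On $\operatorname{Ran}\Theta_X$, the electrons in $X$ occupy distinct orbitals $u_{x'}$. By Cauchy–Schwarz, the second bound therefore reduces to $\iint w|u_{x'}|^2|u_{z'}|^2\lesssim\tau^{1.6}$ for $x'\ne z'$. With $\psi$ in place of $u$, this integral is $\lesssim\tau^2$, by the triangle inequality and $\kappa\ge2\delta$. Now use (7) and (12).

Put $\widehat W_{xz}=(1-\Theta_X)W_{xz}(1-\Theta_X)$, so that $0\le\widehat W_{xz}\lesssim Y_X$. Cauchy–Schwarz for the positive form $W_{xz}$ gives
$$b^{-1}\|W_{xz}-\widehat W_{xz}\|_*\lesssim b^{-1}(\tau^{1.6}+\tau^{0.8}b^{1/2})\lesssim\tau^{0.3}.$$
These differences go into $G$.

*Distant interactions.* If $r=|x-z|_\infty\ge2$, then $W_{xz}\le C\tau^{2(r-1)}\nu_x\nu_z$. By (10), (11) and (13), $b^{-1}\|W_{xz}\|_*\lesssim\tau^{2r-3}$. The term is supported in $X(x,r+C)$ and goes into $G$.

*One-body terms.* Split $d\Gamma(h-b)$ using $Q$ and $1-Q$. The off-diagonal part is $\sum_{x,\sigma}a^*_\sigma(Qhu_x)c_{x\sigma}+\text{h.c.}$ By (8),
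$$\|a_\sigma(Qhu_x)\Psi\|^2\lesssim\tau^{1.6}\sum_{z\sim x}T_z(\Psi).$$
After division by $b$, (14) shows that its local terms have norm $\lesssim\tau^{0.3}$.

By (8), the $(1-Q)$ block divided by $b$ equals
$$\sum_{x\in B,\sigma}c^*_{x\sigma}c_{x\sigma}+\sum_{x\in A}\Big(1-\sum_\sigma c^*_{x\sigma}c_{x\sigma}\Big)-R^{-1}\sum_{|x-z|=1,\sigma}c^*_{z\sigma}c_{x\sigma},$$
up to a constant and local terms of norm $\lesssim\tau^{0.4}$. By (14), compressing a bounded local term with $\Theta_X$ changes it by $O(b^{1/2})$ in $\|\cdot\|_*$. The compressed hopping is $R^{-1}\mathcal T$. The compressed on-site term is $\Theta_x-p_x$, which differs from $1-p_x$ by at most $b$ in $\|\cdot\|_*$.

This proves (6) and the bound on $G_{x,r}$, with
$$b\sum_xF_x^{\rm hi}=d\Gamma\big(Q(h-b)Q\big)+\sum_{|x-z|_\infty\le1}\widehat W_{xz}.$$
The blocks $Q_x(h-b)Q_z$ vanish unless $z\sim x$, and $\pm d\Gamma(Q_x(h-b)Q_z+\text{h.c.})\lesssim T_x+T_z$. This gives the upper bound on $F_x^{\rm hi}$.

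### Step 5. The lower bound

Put $\Xi_x=T_x+\widehat W_{xx}$. By (9), it suffices to show that $Y\lesssim\sum_x\Xi_x$. From (15), $W_{xx}\lesssim\widehat W_{xx}+\tau^{1.6}$. Step 3 therefore gives
$$Y_x\lesssim\sum_{z\sim x}\Xi_z+1. \tag{16}$$

Let $\chi$ be the normalized indicator of the ball of diameter $r_w$ about $Rx$. Then $W_{xx}(\Psi)\ge w_0\|a_\uparrow(\chi)a_\downarrow(\chi)\Psi\|^2$. By (7),
$$\chi=\alpha u_x+Q\chi+\chi',\qquad\alpha\ge c>0,\qquad\|\chi'\|\lesssim\tau^{0.4}.$$
Also $\|a_\sigma(Q\chi)\Psi\|^2\le\sum_{z\sim x}T_z(\Psi)$. Substitute $\alpha u_x=\chi-Q\chi-\chi'$ in $c_{x\uparrow}c_{x\downarrow}$ and expand. This yields
$$1-\Theta_x\le T_x+c^*_{x\uparrow}c_{x\uparrow}c^*_{x\downarrow}c_{x\downarrow}\lesssim\sum_{z\sim x}\Xi_z+\tau^{0.8}. \tag{17}$$

All nonconstant terms in (16) and (17) annihilate $\operatorname{Ran}\Theta_X$ for some box $X$ of bounded radius. Apply both inequalities to $(1-\Theta_X)\Psi$. This multiplies their constant terms by $1-\Theta_X\le\sum_{z\in X}(1-\Theta_z)$.

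Summing the improved (17) and absorbing its small last term gives $\sum_x(1-\Theta_x)\lesssim\sum_x\Xi_x$. Summing the improved (16) then gives $Y\lesssim\sum_x\Xi_x$. Proposition 6 is proved. ∎

## 4. Ring exchange

**Lemma 8.** *For each integer $m\ge4$ there is $C_m$ such that, for all sufficiently small $\varepsilon>0$, uniformly in $L$, there is a circuit $\mathcal U$ with*
$$\mathcal U^*(K^0+\varepsilon\mathcal T)\mathcal U=\mathrm{const}+\sum_xF^{\rm lo}_x+\sum_xG^{\rm lo}_x,\qquad\sum_xF^{\rm lo}_x\ge\frac{\varepsilon^4}8(K^0+D).$$
*Here $F_x^{\rm lo}$ is reduced on $X(x,C_m)$ and $G_x^{\rm lo}$ is supported there. In operator norm, $\|F_x^{\rm lo}\|\le2$ and $\|G_x^{\rm lo}\|\le C_m\varepsilon^{m+1}$. The circuit has at most $C_m$ layers. Its gates have diameter at most $C_m$ and commute with every $Y_x$.*

*Proof.* Constants may depend on $m$.

*Normal form.* We use a local Schrieffer–Wolff transformation, as in [16]. Call each directed term of $-\mathcal T$ a *hop*. An operator has *degree $j$* if it is a linear combination of products of $j$ hops and any number of projections $p_x$. Such operators commute with every $Y_x$. Each product is an eigenvector of $[K^0,\cdot]$ with integer eigenvalue.

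Suppose the orders below $j$ have been treated. The coefficient of $\varepsilon^j$ is a sum of local Hermitian operators $\mathcal B_x$ of degree $j$. Write $\mathcal B_x=\sum_\nu\mathcal B_x^\nu$ with $[K^0,\mathcal B^\nu_x]=\nu\mathcal B^\nu_x$. Conjugate by the gates
$$\exp\Big(-\varepsilon^j\sum_{\nu\ne0}\mathcal B^\nu_x/\nu\Big),$$
arranged in boundedly many layers. This replaces $\mathcal B_x$ by $Z_{j,x}=\mathcal B_x^0$ and leaves lower orders unchanged.

After $m$ steps, each conjugated local term is analytic in $\varepsilon$, with uniformly bounded support and derivatives. Taylor's theorem gives
$$\mathcal U^*(K^0+\varepsilon\mathcal T)\mathcal U=K^0+\sum_{j=1}^m\varepsilon^jZ_j+\sum_xG_x^{\rm lo},\qquad Z_j=\sum_xZ_{j,x}.$$

*Closed sequences of hops.* Put $P=P_\Lambda$. Consider at most four hops that start and end with exactly the $A$-sites occupied. Their net current is divergence free.

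If this current vanishes, at most two bonds are used. The electrons cannot pass one another, so the sequence acts as the identity on spins.

Otherwise, since $L\ge6$, the current runs once around a unit square. The square has one empty vertex, so each orientation determines exactly one sequence. It permutes the three electrons cyclically. The fermionic sign is $+$, and $K^0=2$ in each of the three intermediate states.

In particular, every operator of degree at most three compresses to a scalar on $\operatorname{Ran}P$. Thus $Z_jP$ is a multiple of $P$ for $j\le3$.

*Fourth order.* Write $\mathcal U=\sum_j\varepsilon^j\mathcal U_j$, where $\mathcal U_j$ has degree $j$. Comparing coefficients gives
$$K^0\mathcal U_jP+\mathcal T\mathcal U_{j-1}P=\sum_{i=1}^j\mathcal U_{j-i}Z_iP\qquad(1\le j\le4).$$
Let $\mathcal R=(K^0)^{-1}(1-P)$, which has degree zero. By induction, for $j\le3$ we have $\mathcal U_jP=(-\mathcal R\mathcal T)^jP$ up to terms of lower degree. Multiplying the equation for $j=4$ by $P$ gives
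$$Z_4P=-P\mathcal T(\mathcal R\mathcal T)^3P+\mathrm{const}\cdot P .$$
A square with $A$-vertices $x,x',x''$ therefore contributes $-\frac18(\omega+\omega^{-1})$, where $\omega$ is the cyclic permutation of their spins. The antisymmetrizer of three spins ½ vanishes, so
$$\omega+\omega^{-1}=2-2D_\square,\qquad D_\square:=D_{xx'}+D_{x'x''}+D_{xx''}.$$
Hence $Z_4P=\frac14\sum_\square D_\square P+\mathrm{const}\cdot P$.

*The operator inequality.* Let $X$ be a box supporting $Z_{j,x}$. This operator is invariant and commutes with $P_X$, so it acts as a scalar on $\operatorname{Ran}\Pi_X$. Subtract that scalar. Then $Z_{j,x}$ is reduced, and we set
$$F_x^{\rm lo}=1-p_x+\sum_{j=1}^m\varepsilon^jZ_{j,x}.$$

Each of $Z_1,Z_2,Z_3$ and $Z_4-\frac14\sum D_\square$ now annihilates $\operatorname{Ran}P$. We claim that each lies between $-CK^0$ and $CK^0$.

To see this, multiply each local term by its $P_X$. Expand the result in operators $sP_X$, where $s$ is a product of Pauli matrices on $A\cap X$. Then replace $sP_X$ by $sP_{\operatorname{supp}s}$. These operations change the local term by at most $\pm C(1-P_X)$. The resulting total is zero, because the Pauli products are linearly independent on $\operatorname{Ran}P$. This proves the claim.

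For $j\ge5$, (1) gives $\pm Z_j\le C(K^0+D)$. Also $\sum D_\square\ge D$. Therefore
$$\sum_xF^{\rm lo}_x\ge(1-C\varepsilon)K^0+(\varepsilon^4/4-C\varepsilon^5)D,$$
which proves the lemma. ∎

## 5. Proof of Theorem 1

Conjugate (6) by the circuit of Lemma 8, with $\varepsilon=1/R$, and put
$$F_x=F_x^{\rm lo}+\mathcal U^*F_x^{\rm hi}\mathcal U .$$
Since $\mathcal U$ commutes with each $Y_x$, both bounds on $F^{\rm hi}$ in Proposition 6 are unchanged. The upper bound also shows that $\mathcal U^*F_x^{\rm hi}\mathcal U$ annihilates $\ker Y_X$. Hence $F_x$ is reduced on a box whose radius depends only on $m$ and $d$.

Consequently there is $C_2\ge5$, **independent of $m$**, such that $F=\sum F_x$ satisfies the hypotheses of Theorem 2 with $M=R^{C_2}$, once $R$ is large in terms of $m$. Fix $m\ge C_2q_0$.

The terms $G_x^{\rm lo}$ have bounded range and norm at most $C_mR^{-m-1}$. Every gate of $\mathcal U$, with support $Z$, satisfies the hypothesis of Lemma 4 with $a=1+|Z|$. So $\mathcal U^*G_{x,r}\mathcal U$ is supported in $X(x,r+C'_m)$ and has norm $\lesssim C'_m\tau^{0.3}e^{-r}$. For large $R$, these terms together satisfy the hypothesis on $G$ in Theorem 2.

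We obtain an invariant unitary $U$ and a constant $E$ with
$$U^*(H-\mu\mathcal N)U-E\ge\frac b{2M}(K+D), \tag{18}$$
where the left side annihilates $\operatorname{Ran}\Pi_\Lambda$. Neither the threshold for $R$ nor $b/(2M)$ depends on $L$ or $V'$.

*Part 1.* By (1), $\ker(K+D)=\operatorname{Ran}\Pi_\Lambda$. The ground space of $H-\mu\mathcal N$ is therefore $U\operatorname{Ran}\Pi_\Lambda$. Since $U$ is invariant, this is a single multiplet with $|A|=N_0$ electrons and spin $N_0/2$.

*Part 2.* Work at particle number $N_0$ and spin $S$. By (2), the sum of the singlet projections over all electron pairs is at least $\frac14N_0(N_0/2-S)$. The pairs involving a site with $p_x=0$ contribute at most
$$N_0\sum_xn_x(1-p_x)\le N_0K .$$
The other pairs contribute $\sum_{\{x,z\}\subset A}D_{xz}$.

We bound this sum by a path argument, as in [17]. Join $x$ to $z$ by changing one coordinate at a time, and bypass each $B$-site within its box of radius one. These paths have length at most $CL$, and each site lies on at most $CL^{d+1}$ of them. By (3),
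$$D_{xz}\le K_{\rm path}+CL\sum_{e\in\text{path}}D_e .$$
Summing gives $N_0(N_0/2-S)\le CL^{d+2}(K+D)$ on this sector. Now apply (18).

*Part 3.* Since $b\le1$ and $Y_x\ge n_x(n_x-1)$, we have $k_x\ge|n_x-1_A(x)|$. Hence $K\ge|\mathcal N-N_0|$, and (18) gives the claim. ∎
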